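\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\def\eps{\epsilon}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\T{\mathbb T}
\def\sB{\mathsf B}
\def\sJ{\mathsf J}
\def\sS{\mathsf S}
\def\sI{\mathsf I}
\def\sE{\mathsf E}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\sgn{\operatorname{sgn}}
\def\tmix{t_{\mathrm{mix}}}

\title{Sharp phase transition for the noisy majority vote process\\ on trees and random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the phase diagram of the noisy majority vote process on regular trees of large degree. There is a single critical noise, the process is ergodic at and above it, and there is a continuum of equilibria below it. The transition is continuous, with the exponents of the mean-field Ising model. On a random regular graph of the same degree with $n$ vertices, the mixing time is $O(\log n)$ above the critical noise, $n^{1/2+o(1)}$ at it, and exponential in $n$ below it.
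\end{abstract}

\section{Introduction}

\subsection{Noisy majority vote process}
Let $G$ be a $d$-regular graph with vertex set $V$, and let $N(x)$ be the set of neighbors of $x$. The \textbf{vote} at $x$ in a configuration $\sigma\in\{-1,1\}^V$ is
\[
v_x(\sigma)=\sgn\Big(\sum_{y\in N(x)}\sigma_y+\frac{\sigma_x}2\Big).
\]
This is the majority among the neighbors, with ties resolved in favor of the current spin. In the noisy majority vote process $(\sigma(t))_{t\ge0}$ with noise $\eps\in(0,1)$, all vertices update simultaneously and independently: $\sigma_x(t+1)$ equals $v_x(\sigma(t))$ with probability $1-\eps$, and is a fair random sign with probability $\eps$. An equilibrium is an invariant probability measure. The process is \textbf{ergodic} if it has a unique equilibrium and converges to it from every initial configuration.

On the $d$-regular tree $\T_d$ the process is ergodic for $\eps$ close to $1$. Non-ergodicity for $\eps$ close to $0$ was proved by Bramson and Gray \cite{BG} for $d\ge5$ (in continuous time) and by Ding and Huang \cite{DH} for $d\geq3$. These results leave the transition itself undescribed. Is there only one transition? Is it continuous? Does it look like that of the Ising model? The process is not reversible, its equilibria have no known formula, and no correlation inequality is available to compare two noise levels. We answer all three questions when the degree is large.

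\begin{thm}\label{thm:main}
There is an absolute constant $d_0$ such that for every $d\ge d_0$ there exists $\eps_c=\eps_c(d)\in(0,1)$ with the following properties.
\begin{enumerate}[(1)]
\item If $\eps\ge\eps_c$, the noisy majority vote process on $\T_d$ is ergodic.
\item If $\eps<\eps_c$, it has a continuum of mutually singular equilibria.
\end{enumerate}
Moreover, $1-\eps_c=(1+o(1))\sqrt{\pi/(2d)}$ as $d\to\infty$.
\end{thm}

Let $m_t=\E\sigma_x(t)$ for the process on $\T_d$ started from all plus. This sequence decreases to a limit $m_\infty$. We write $A\asymp B$ if $A=hB$ with $h$ between two positive absolute constants.

\begin{thm}\label{thm:exponents}
Let $d\ge d_0$ and $|\eps-\eps_c|\le 1/(10\sqrt d)$. There is a number $\Lambda=\Lambda(d,\eps)$, with $\log\Lambda\asymp\sqrt d\,(\eps_c-\eps)$, such that
\begin{equation}\label{eq:crossover}
m_t\asymp d^{-1/2}\Big(\sum_{s=0}^{t-1}\Lambda^{-2s}\Big)^{-1/2}\qquad\text{for all }t\ge1 .
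\end{equation}
In particular,
\begin{align*}
-\lim_{t\to\infty}t^{-1}\log m_t&\asymp\sqrt d\,(\eps-\eps_c)&&\text{if }\eps>\eps_c,\\
m_t&\asymp(dt)^{-1/2}&&\text{if }\eps=\eps_c,\\
m_\infty&\asymp d^{-1/4}(\eps_c-\eps)^{1/2}&&\text{if }\eps<\eps_c .
\end{align*}
\end{thm}

The exponents $1$, $1/2$ and $1/2$ are those of the mean-field Ising model. They hold exactly for each fixed $d\ge d_0$. We do not compute $d_0$, and our method does not cover small degrees or the lattice $\mathbb Z^d$.

\subsection{Related works}
Four lines of research are close to this paper.
\begin{enumerate}[i]
\item Small noise.

The proof in \cite{BG} compares the process with an auxiliary one and gives uncountably many equilibria. The proof in \cite{DH} is an induction on the probability that a set of vertices is minus. Both treat noise events as rare. Near $\eps_c$ the situation is the opposite, since only a fraction of order $d^{-1/2}$ of the updates are votes.

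\item Predictions for the critical point.

Grinstein, Jayaprakash and He \cite{GJH} argued that non-reversible spin systems with up-down symmetry belong to the Ising universality class, and the majority vote has been a standard test case since \cite{dO}. On sparse random graphs it has been studied by simulation \cite{PM}, by mean-field theory \cite{CSHZH}, which predicts the leading order of $\eps_c$, and by pair approximations \cite{Gl}. We know of no earlier proof that the critical point is unique, or of any critical exponent, for this process on an undirected graph of bounded degree.

\item Dynamics on trees.

The recursion for single-vertex trajectories in Section~\ref{sec:cavity} is the dynamic cavity method, which Kanoria and Montanari \cite{KM} developed for majority dynamics without noise; see also the local-field equations of \cite{LRW}. This recursion has unbounded memory, which is usually truncated in applications \cite{DA}. We control it uniformly in time. The plan of deriving a renewal equation with small memory in high degree is that of the lace expansion \cite{HS}, and our convergence proof uses the Kirkwood--Salsburg argument for polymer models \cite{GK}.

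\item Mixing of the Ising model.

On the complete graph, Glauber dynamics needs order $\log n$ sweeps above the critical temperature, order $\sqrt n$ at it, and exponentially many below it; see \cite{LLP}. On random regular graphs the transition occurs at the tree threshold \cite{MS,DM}, and bounds at the critical point are recent \cite{CCYZ}; see also \cite{PS}. These works rely on the Gibbs measure. Theorem~\ref{thm:mixing} below gives the same three regimes for the majority vote.
\end{enumerate}

\subsection{A word on proof strategy for $\T_d$}
If each vertex ignored its parent, its inputs would be independent and the magnetization would obey a one-dimensional recursion. This comparison locates the transition to leading order. It says nothing close to the critical point, where an error of any fixed size can change the outcome.

The error comes from feedback: a spin influences its neighbors, and they later influence it. We show that the total effect of feedback is an absolutely convergent power series in certain averaged votes at earlier times, with exponentially small dependence on the distant past (Proposition~\ref{prop:closed}). The series converges at the critical point itself, because the slowly relaxing averages are kept as its variables and only the rest is expanded. To obtain the decay in time we attach a switch to each time step. Turning off a switch erases the past, and the series still converges when every switch has weight $16$. What remains is a scalar recursion with a linear term and a restoring cubic term.

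\subsection{The extension to random regular graphs}
On a finite graph the process has a unique equilibrium. Let $\tmix$ be the first time at which the law of the process is within total variation distance $1/4$ of it, from every initial configuration.

\begin{thm}\label{thm:mixing}
Fix $d\ge d_0$ and $\eps\in(0,1)$, and let $G$ be a uniformly random simple $d$-regular graph on $n$ vertices. There are $C,c>0$, depending on $d$ and $\eps$, such that with probability tending to one as $n\to\infty$,
\[
\tmix\le C\log n\ \text{ if }\eps>\eps_c,\qquad
\tmix=n^{1/2+o(1)}\ \text{ if }\eps=\eps_c,\qquad
\tmix\ge e^{cn}\ \text{ if }\eps<\eps_c .
\]
\end{thm}

At the critical point we need the drift of the magnetization up to an error much smaller than $n^{-3/4}$. We obtain it by running the process on the universal cover of $G$ for time $5\log n$, which far exceeds the diameter of $G$. The resulting expected magnetization is an observable on $G$ whose drift is cubic, up to an error $n^{-0.9}$.

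\section{Proof of Theorems \ref{thm:main} and \ref{thm:exponents}: the recursion procedure}
In this section and the next we prove the theorems from one proposition and four lemmas. The proposition is proved in Section~\ref{sec:prop} and the lemmas in Section~\ref{sec:ingredients}.

\subsection{Notations}
We always assume that $d$ exceeds a large absolute constant. The constants $C,c>0$ and those implicit in $O(\cdot)$ are absolute, while $C_*,c_*$ and $O_*(\cdot)$ may depend on $d$ and $\eps$. All of them may change from line to line. We write $\delta=\delta(d)\ge d^{-1/2}$ for a function that tends to $0$ slowly enough for Lemma~\ref{lem:onestep} and Proposition~\ref{prop:closed} to hold. Put
\[
D=d-1,\qquad\theta=1-\eps,\qquad\lambda=\theta\sqrt{2d/\pi},\qquad
g(u)=\operatorname{erf}\big(\tfrac{\sqrt\pi}2\lambda u\big),\qquad q(u)=\lambda u-g(u).
\]
For $\lambda\in[0.9,1.1]$ and $|u|\le1$ we have
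\begin{equation}\label{eq:g}
0.74\le g(u)/u\le1.1,\qquad0.4\le g'(u)\le1.1,\qquad q'(u)\asymp u^2 .
\end{equation}

For $a\in[-1,1]^V$ let $\pi_a$ be the product measure in which $\sigma_x$ has mean $\theta a_x$. Given $\sigma(t)$, the law of $\sigma(t+1)$ is $\pi_{v(\sigma(t))}$. For the process on $\T_d$ with initial law $\pi_a$, let
\[
\mu_x(t)=\mu^a_x(t)=\theta^{-1}\E\sigma_x(t)\in[-1,1].
\]
This is an odd, increasing, multi-affine function of $a$, and it equals $m_{t+1}/\theta$ when $a\equiv1$.

Processes with different initial configurations are driven by the same noise, which preserves their order. We write $\sigma^\pm(t)$ for those started from all plus and all minus. On $\T_d$ we have $m_t=\P(\sigma_x^+(t)\ne\sigma_x^-(t))$, so $m_\infty=0$ implies ergodicity.

The following elementary lemma will handle $\lambda\notin[0.9,1.1]$.

\begin{lem}\label{lem:onestep}
\begin{enumerate}[(a)]
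\item Let $\lambda\le1.1$. Take two processes on a $d$-regular graph with ordered initial configurations, and let $p_t(x)$ be the probability that they differ at $x$ at time $t$. For $t\ge1$,
\[
p_{t+1}(x)\le\frac{(1+\delta)\lambda}{d+1}\sum_{z\in N(x)\cup\{x\}}p_t(z).
\]
\item There are absolute constants $0<\alpha_1<\alpha_2<1$ such that the following holds for $\lambda\ge1.1$. If $\xi^1,\dots,\xi^D$ are independent signs with means $\theta a_i$, where $|a_i|\le1$ and $\sum_ia_i\ge\alpha_1D$, then $\P(\sum_i\xi^i\ge2)\ge(1+\alpha_2)/2$.
\end{enumerate}
\end{lem}

\subsection{A closed recursion via update history}
For a directed edge $e=(x,p)$, write $\bar e=(p,x)$. The \textbf{children} of $e$ are the $D$ directed edges $(z,x)$ with $z\ne p$. Descendants are defined by iteration, with $e$ itself in generation $0$. For a function $u$ on directed edges, let $(\sB u)_e$ be the average of $u$ over the children of $e$, and let $(\sJ u)_e=u_{\bar e}$.

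\begin{defi}\label{def:remainder}
Fix a directed edge $e$ of $\T_d$ and a time $t$. A \textbf{remainder of memory $k$} is a power series $R=\sum_\alpha r_\alpha u^\alpha$ in the variables $u_f(t-j)$, where $1\le j\le k$ and $f$ is a descendant of $e$ or $\bar e$ of generation at most $k$. We require that all its monomials have odd degree, and that it is invariant under the automorphisms of $\T_d$ fixing $e$. Its norm is $\|R\|=\sum_\alpha|r_\alpha|2^{|\alpha|}$. By invariance, $R$ can be evaluated on an array $u$ at any edge and any time; we denote the value by $R[u]_e(t)$.
\end{defi}

\begin{prop}\label{prop:closed}
Let $\lambda\le1.1$. There are remainders $R_k,R_k'$ of memory $k$, for $k\ge1$, with
\begin{equation}\label{eq:norm}
\sum_{k\ge1}16^k\big(\|R_k\|+\|R'_k\|\big)\le\delta,
\end{equation}
such that the following holds. For every $a$ there is an array $u_e(t)\in[-1,1]$ which satisfies, for all $e=(x,p)$ and $t\ge0$, the initial condition $u_e(0)=a_x$ and
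\begin{align}
u_e(t+1)&=g\big((\sB u(t))_e\big)+\sum_{k=1}^{t+1}R_k[u]_e(t+1),\label{eq:closed}\\
\mu^a_x(t)&=u_e(t)+\sum_{k=1}^{t}R'_k[u]_e(t).\label{eq:observable}
\end{align}
The coefficients of $R_k$ and $R'_k$ are real, and they extend holomorphically in $\lambda$ to the disc $|\lambda|<3/2$, where \eqref{eq:norm} still holds.
\end{prop}

On arrays bounded by $1$, the partial derivative of $R$ in a variable $\mathsf v$ is at most $\sum_\alpha|r_\alpha|\alpha_{\mathsf v}$ in absolute value. These bounds sum to at most $\|R\|$, and by invariance they are constant over each generation at each time. Hence there are convex combinations $\mathsf M_j$ of the operators $\sB^\ell$ and $\sJ\sB^\ell$ such that, for two arrays $u,u'$ bounded by $1$,
\begin{equation}\label{eq:lip}
\sum_{k=1}^t\big|R_k[u](t)-R_k[u'](t)\big|\le\delta\sum_{j=1}^t16^{-j}\,\mathsf M_j\,|u(t-j)-u'(t-j)| .
\end{equation}
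The same holds for $R'_k$.

\subsection{The case of a constant array}\label{sec:scalar}
Let $\lambda\in[0.9,1.1]$, and consider arrays $u_e(t)=u_t$ that do not depend on $e$. Let $c_j$ be the coefficient of $u_{t-j}$ in the linear part of $g(u_{t-1})+\sum_{k\ge1}R_k[u](t)$. Then $|c_1-\lambda|\le\delta$ and $|c_j|\le\delta16^{-j}$ for $j\ge2$. By Cauchy's estimate, the $\lambda$-derivatives of $c_1-\lambda$ and of $c_j$ obey the same bounds up to a constant. Therefore the equation
\[
\Lambda=\sum_{j\ge1}c_j\Lambda^{1-j}
\]
has a unique solution in $[0.8,1.2]$, and
\[
\Lambda=\lambda+O(\delta),\qquad\frac{d\Lambda}{d\lambda}=1+O(\delta).
\]
So there is a unique $\lambda_c=1+O(\delta)$ at which $\Lambda=1$, and $\log\Lambda\asymp\lambda-\lambda_c$. We define
\[
\eps_c=1-\lambda_c\sqrt{\pi/(2d)}.
\]

Put $\gamma_j=\sum_{i>j}c_i\Lambda^{j-i}$. Then $\gamma_0=1$, $\gamma_j=O(\delta16^{-j})$ for $j\ge1$, and $\Lambda\gamma_j=c_{j+1}+\gamma_{j+1}$. For a sequence $(u_t)_{t\ge0}$, extended by zero to $t<0$, define
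\[
w_t=\sum_{j\ge0}\gamma_ju_{t-j},\qquad U_t=\max_{j\ge0}\,(2/3)^j|u_{t-j}| .
\]
With this choice,
\begin{equation}\label{eq:w}
w_t=u_t+O(\delta U_t),\qquad w_{t+1}-\Lambda w_t=u_{t+1}-\sum_{j\ge1}c_ju_{t+1-j}.
\end{equation}
Suppose that $u_t\in[-1,1]$ satisfies \eqref{eq:closed} with an extra term $f_t$ on the right. The variables in $R_k[u](t+1)$ are bounded by $(3/2)^kU_t$, and the nonlinear monomials of $R_k$ have degree at least $3$. So \eqref{eq:norm} gives
\begin{align}
u_{t+1}&=g(u_t)+O(\delta U_t)+f_t,\label{eq:rough}\\
w_{t+1}&=\Lambda w_t-q(u_t)+O\big(\delta U_t^3+\delta8^{-t}U_t\big)+f_t .\label{eq:fine}
\end{align}
The term $\delta8^{-t}U_t$ accounts for the linear parts of $R_k$ with $k>t+1$.

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
We prove \eqref{eq:crossover} for all $\lambda\in[0.9,1.1]$, which includes the stated range. Take $a\equiv1$, so that the array in Proposition~\ref{prop:closed} is constant, $u_0=1$ and $f_t=0$. If $u_t=U_t>0$, then \eqref{eq:g} and \eqref{eq:rough} give $u_{t+1}/u_t\in[0.7,1.2]$, and hence $u_{t+1}=U_{t+1}$. Thus $u_t=U_t>0$ for all $t$. By \eqref{eq:w} and \eqref{eq:observable}, both $w_t$ and $m_{t+1}/\theta$ equal $(1+O(\delta))u_t$. Now \eqref{eq:fine} reads
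\[
w_{t+1}=\Lambda w_t\big(1-h_tw_t^2+O(\delta8^{-t})\big),\qquad h_t\asymp1,
\]
and the bracket is at least $1/2$. Taking inverse squares,
\[
\Lambda^{2t+2}w_{t+1}^{-2}=\big(1+O(\delta8^{-t})\big)\Lambda^{2t}w_t^{-2}+h_t'\Lambda^{2t},\qquad h_t'\asymp1 .
\]
Since $w_0=1$, we get $w_t^{-2}\asymp\sum_{s=0}^t\Lambda^{-2s}$, which is \eqref{eq:crossover}.
\end{proof}

\subsection{Construction of equilibria}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $m_\infty=0$ for $\lambda\le0.9$ by Lemma~\ref{lem:onestep}(a), and for $0.9\le\lambda\le\lambda_c$ by \eqref{eq:crossover}. This proves (1).

Let $\lambda>\lambda_c$. Let $H$ be a half-tree, that is, a component obtained by deleting one edge, rooted at the endpoint of that edge. Let $A_k$ be the average spin in generation $k$ of $H$. We claim that
\begin{equation}\label{eq:halftree}
\lim_{k\to\infty}\limsup_{t\to\infty}\ \sup_{\sigma(0)\equiv1\text{ on }H}\P\big(A_k(\sigma(t))\le0\big)=0 .
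\end{equation}

Suppose first that $\lambda\ge1.1$. Run a second process on $H$, from all plus and with the same noise, in which a vertex votes plus exactly when the spins of its children sum to at least $2$. It stays below $\sigma(t)$. At each time its spins in one generation are i.i.d., and by Lemma~\ref{lem:onestep}(b) and induction their mean is at least $\theta\alpha_2$. Chebyshev's inequality gives \eqref{eq:halftree}.

Suppose now that $\lambda_c<\lambda\le1.1$, so that $m_\infty>0$. For $x$ in generation $k$ of $H$ we have
\[
\P\big(\sigma_x(t)\ne\sigma^+_x(t)\big)\le d^{-k/2}.
\]
This is clear for $k=0$ and for $t\le1$. It propagates in time by Lemma~\ref{lem:onestep}(a), because $\frac2d(\sqrt d+1+D/\sqrt d)\le1$. So it suffices to treat $\sigma^+$. Fix $s$, and restart $\sigma^+$ from all plus at time $t-s$. At time $t$ the restarted process dominates $\sigma^+(t)$, its spins have mean $m_s$, and they are independent at distance greater than $2s$. Hence, uniformly in $t\ge s$,
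\[
\E|A_k(\sigma^+(t))-m_\infty|\le2(m_s-m_\infty)+o(1)\qquad\text{as }k\to\infty.
\]
Letting $s\to\infty$ proves \eqref{eq:halftree}.

Choose disjoint half-trees $H_1,H_2,\dots$, and a sequence $k_i$ along which the upper limits in \eqref{eq:halftree} are summable. Given signs $s_1,s_2,\dots$, start from a configuration equal to $s_j$ on each $H_j$. Any limit point of the Ces\`aro averages of the laws of $\sigma(t)$ is an equilibrium. Under it, by \eqref{eq:halftree} and the Borel--Cantelli lemma, the average over generation $k_i$ of $H_j$ has sign $s_j$ for all large $i$, almost surely. So different sign sequences give mutually singular equilibria.
\end{proof}

\section{Proof of Theorem \ref{thm:mixing}: the lifting procedure}

\subsection{The slow observable}
\begin{defi}
A simple $d$-regular graph on $n$ vertices is \textbf{good} if the following hold.
\begin{enumerate}[(G1)]
\item All adjacency eigenvalues except the largest are at most $3\sqrt d$ in absolute value.
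\item For each $1\le\ell\le\log^2n$, a uniformly chosen non-backtracking walk of length $\ell$ ends at its starting point with probability at most $n^{-0.99}$.
\end{enumerate}
\end{defi}

A random regular graph is good with probability tending to one. Indeed, by Friedman's theorem \cite{Fr} the eigenvalues in (G1) are at most $2\sqrt{d-1}+o(1)$ in absolute value. For (G2), expose the configuration model along the walk. The walk revisits a vertex with probability $O(\ell^2/n)$, and the configuration model is simple with probability at least $c_*$, so Markov's inequality applies. From now on $G$ is good, $V$ is its vertex set, and $n$ is large. We write $P$ for the transition operator on $G$, and $\nabla_yf$ for half the change in $f$ when $\sigma_y$ goes from $-1$ to $1$.

Lift $a\in[-1,1]^V$ to the universal cover $\T_d$. The resulting $\mu^a_x(t)$ and $u_e(t)$ descend to functions on the vertices and directed edges of $G$. They refer to the process on the tree, with independent noise at all lifts of a vertex. Define
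\[
\bar\mu_t^a=\frac1n\sum_{x\in V}\mu_x^a(t),\qquad W_t(\sigma)=\bar\mu_t^{\,v(\sigma)},\qquad\cE_t(a)=\pi_a(W_t)-\bar\mu^a_{t+1}.
\]
The function $W_t$ is odd and increasing, $W_0$ is the average vote, and
\begin{equation}\label{eq:PW}
PW_t=W_{t+1}+\cE_t\circ v .
\end{equation}
Put $T=\lceil5\log n\rceil$ and $\lambda_*=\max\{\lambda,1\}+\delta$.

\begin{lem}\label{lem:lift}
Let $\lambda\in[0.9,1.1]$ and $t\le T$. With $\chi_t=C_*(1+t)^2\lambda_*^{3t}$, we have
\[
\sum_y\sup_a|\partial_y\cE_t(a)|\le\chi_t\,n^{-0.99},\qquad\max_y\sum_z\|\nabla_z\nabla_yW_t\|_\infty\le\chi_t/n .
\]
\end{lem}

Since $\cE_t(0)=0$, the first bound also controls $|\cE_t|$. If $\lambda\le\lambda_c$, then $\lambda_*=1+O(\delta)$ and so $\chi_T\le n^{0.01}$.

\begin{lem}\label{lem:response}
Let $0.9\le\lambda\le\lambda_c$. Then $\partial\bar\mu^a_t/\partial a_z=n^{-1}\Lambda^te^{o(t)}$ as $t\to\infty$, uniformly in $G$, $a$ and $z$.
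\end{lem}

\begin{lem}\label{lem:drift}
\begin{enumerate}[(a)]
\item Let $\lambda_c<\lambda\le1.1$. There are $\omega\in(0,m_\infty/(2\theta))$ and integers $t_0,L$, not depending on $G$ or $a$, such that $\bar\mu^a_{t_0}\in[\omega,2\omega]$ implies $\bar\mu^a_{t_0+L}\ge2\omega$.
\item Let $\lambda=\lambda_c$, and write $\bar\mu_t=\bar\mu^a_t$ and $\bar\mu_t'=\bar\mu^{a'}_t$. For all $a,a'$ and $t$ there is $h\asymp1$ such that
\[
\bar\mu'_{t+1}-\bar\mu_{t+1}=\big(1-h(\bar\mu_t^2+\bar\mu_t'^{\,2})\big)(\bar\mu_t'-\bar\mu_t)+O_*\big((2/3)^t\big).
\]
\end{enumerate}
\end{lem}

For the upper bounds, let $p_t(y)=\P(\sigma_y^+(t)\ne\sigma^-_y(t))$, which is non-increasing in $t$. Let $\bar p_t$ and $p^*_t$ be its average and its maximum over $y$. Then $\tmix\le t$ as soon as $n\bar p_t\le1/4$. Write
\[
\langle f\rangle_t=\E\big[f(\sigma^+(t))-f(\sigma^-(t))\big],\qquad\text{so that}\quad|\langle f\rangle_t|\le2\sum_y\|\nabla_yf\|_\infty\,p_t(y).
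\]
Let $0.9\le\lambda\le\lambda_c$. We have $2\bar p_{t+1}=\theta\langle W_0\rangle_t$. Applying \eqref{eq:PW} $s$ times and using Lemma~\ref{lem:lift}, we get
\begin{equation}\label{eq:pbar}
\bar p_{t+s+1}\le\langle W_s\rangle_t+n^{-0.9}p_t^*\qquad\text{for }s\le T .
\end{equation}
By (G1), the $T$-step transition probabilities of the walk in Lemma~\ref{lem:onestep}(a) are at most $2/n$. Since $((1+\delta)\lambda)^T\le n^{0.01}$, that lemma gives
\begin{equation}\label{eq:pstar}
p^*_{t+T}\le n^{0.02}\,\bar p_t\qquad\text{for }t\ge1 .
\end{equation}

\subsection{The case $\eps>\eps_c$}
If $\lambda\le0.9$, then $\bar p_{t+1}\le0.95\,\bar p_t$ for $t\geq1$ by Lemma~\ref{lem:onestep}(a), and we are done. If $0.9\le\lambda<\lambda_c$, then $\Lambda<1$. By Lemma~\ref{lem:response} there is an $s$, independent of $n$, with $\|\nabla_yW_s\|_\infty\le1/(8n)$ for all $y$. By \eqref{eq:pbar} and \eqref{eq:pstar},
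\[
\bar p_{t+s+1}\le\tfrac14\,\bar p_t+n^{-0.8}\,\bar p_{t-T}\qquad\text{for }t>T .
\]
Induction gives $\bar p_t\le e^{-c_*(t-2T)}$ with $c_*=\min\{0.1,\frac{\log2}{s+1}\}$. Hence $\tmix\le C_*\log n$.

\subsection{The case $\eps<\eps_c$}
It suffices to find $\omega>0$ and $L\ge1$, independent of $n$, and an odd function $W$ with $\|\nabla_yW\|_\infty\le C_*/n$, such that $W\ge\omega$ at all plus and
\begin{equation}\label{eq:barrier}
W(\sigma)\ge\omega\quad\Longrightarrow\quad P^LW(\sigma)\ge\omega+c_* .
\end{equation}
Indeed, $W(\sigma(L))$ is a function of $nL$ independent noise variables, each of which changes it by at most $C_*/n$. By the bounded differences inequality, the chain observed every $L$ steps leaves $\{W\ge\omega\}$ with probability at most $e^{-c_*n}$ per step. By symmetry this set has equilibrium measure at most $1/2$. Hence $\tmix\ge e^{c_*n}$.

If $\lambda\ge1.1$, take $W=W_0$, $L=1$ and $\omega=(\alpha_1+\alpha_2)/2$. Suppose that $a=v(\sigma)$ has average at least $\omega$. By (G1) and Chebyshev's inequality, for all but a fraction $O(1/d)$ of the vertices $x$, the average of $a$ over any $D$ neighbors of $x$ is at least $\alpha_1$. For these $x$, Lemma~\ref{lem:onestep}(b) gives $\pi_a(v_x)\ge\alpha_2$. This proves \eqref{eq:barrier}.

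If $\lambda_c<\lambda\le1.1$, take $\omega,t_0,L$ from Lemma~\ref{lem:drift}(a), and $W=W_{t_0}$. At all plus, $W\ge m_\infty/\theta\ge\omega$. If $W(\sigma)\ge\omega$, then by lowering spins one at a time we find $\sigma'\le\sigma$ with $W(\sigma')\in[\omega,2\omega]$. By monotonicity, \eqref{eq:PW} and Lemma~\ref{lem:lift},
\[
P^LW(\sigma)\ge W_{t_0+L}(\sigma')-o(1)\ge2\omega-o(1),
\]
which proves \eqref{eq:barrier} again.

\subsection{The case $\eps=\eps_c$}
Let $W=W_T$, and fix $\zeta\in(0,0.01)$. By Theorem~\ref{thm:exponents}, $\max W\asymp T^{-1/2}$. Lemmas~\ref{lem:lift} and \ref{lem:response} give
\begin{equation}\label{eq:Wbounds}
\|\nabla_yW\|_\infty\le n^{-1+o(1)},\qquad\sum_z\|\nabla_z\nabla_yW\|_\infty\le n^{-0.99},\qquad\sum_y\|\nabla_y(\cE_T\circ v)\|_\infty\le n^{-0.9}.
\end{equation}
Since $(2/3)^T\le n^{-2}$, Lemma~\ref{lem:drift}(b) with $a'=0$ gives
\begin{equation}\label{eq:cubic}
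PW=W-hW^3+O(n^{-0.9}),\qquad h\asymp1 .
\end{equation}
Put $F(a)=\pi_a(W)$. Then $\partial_yF=\theta\,\pi_a(\nabla_yW)\ge0$, and $\sum_y\partial_yF=n^{o(1)}$ by Lemmas~\ref{lem:lift} and \ref{lem:response}. Projecting $W$ on the linear functions, we see that
\[
\operatorname{Var}_{\pi_a}W\ge\frac12\sum_y\pi_a(\nabla_yW)^2\ge n^{-1-o(1)}.
\]
Together with the bounded differences inequality, this gives, uniformly in $a$,
\begin{equation}\label{eq:var}
\operatorname{Var}_{\pi_a}W=n^{-1+o(1)},\qquad\pi_a\big(|W-F(a)|^3\big)\le n^{-3/2+o(1)} .
\end{equation}

\begin{proof}[Proof of the lower bound]
Let $\nu$ be the equilibrium. By stationarity and \eqref{eq:var}, we have $\nu(W^2)-\nu((PW)^2)=n^{-1+o(1)}$. By \eqref{eq:cubic} and Young's inequality, $(PW)^2\le W^2-cW^4+O(n^{-1.2})$. Hence $\nu(W^4)\le n^{-1+o(1)}$, and $\nu(W\ge\omega)\to0$ for $\omega=n^{-1/4+\zeta}$.

Start from a configuration with $W\in[2\omega,3\omega]$; one exists by \eqref{eq:Wbounds}. Run the chain for $\lceil n^{1/2-3\zeta}\rceil$ steps, stopping if $W$ leaves $[\omega,4\omega]$. By \eqref{eq:cubic} the accumulated drift of $W$ is $O(\omega n^{-\zeta})$, and by \eqref{eq:var} its martingale part has variance $o(\omega^2)$. So with probability tending to one the chain is not stopped, and $\tmix\ge n^{1/2-3\zeta}$.
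\end{proof}

\begin{proof}[Proof of the upper bound]
The drift contracts differences of $W$ except near $W=0$. There we obtain a contraction from the fluctuations, by a change of coordinate. Put
\[
\psi(w)=w+n^{-1/4-2\zeta}\arctan(n^{1/4}w),\qquad\Psi=\psi(W),\qquad\kappa=n^{-1/2-3\zeta}.
\]
Then $1\le\psi'\le2$, $|\psi''(w)|\le Cn^{-2\zeta}\min\{n^{1/4},|w|^{-1}\}$ and $|\psi''''|\le Cn^{3/4}$. Also $\psi'''(w)\le-\frac14n^{1/2-2\zeta}$ for $|w|\le\frac12n^{-1/4}$, while $\psi'''\le2n^{1/2-2\zeta}$ everywhere. So by \eqref{eq:var}, for all $w$ and $a$,
\begin{equation}\label{eq:phi}
\psi'(w)+\tfrac12\psi'''(w)\operatorname{Var}_{\pi_a}W\le\phi(w):=\psi'(w)+n^{-\zeta}w^2-\kappa .
\end{equation}

We have $\nabla_y\Psi=\psi'(W)\nabla_yW+O(n^{-7/4+o(1)})$. For a product measure, $|\operatorname{Cov}(f_1,f_2)|\le\sum_z\|\nabla_zf_1\|_\infty\|\nabla_zf_2\|_\infty$. By \eqref{eq:Wbounds}, the covariance of $\psi'(W)$ and $\nabla_yW$ is therefore $O(n^{-1.74+o(1)})$. Expanding $\psi'(W)$ to second order around $F(a)$ and using \eqref{eq:var} and \eqref{eq:phi}, we obtain
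\begin{equation}\label{eq:dPsi}
\partial_y\,\pi_a(\Psi)\le\phi(F(a))\,\partial_yF(a)+n^{-1.7}.
\end{equation}

Let $\sigma\le\sigma'$ differ only at $y$. Write $w_0=W(\sigma)$ and $\Delta=W(\sigma')-W(\sigma)\geq0$. Integrating \eqref{eq:dPsi} along the segment from $v(\sigma)$ to $v(\sigma')$ gives
\[
P\Psi(\sigma')-P\Psi(\sigma)\le\int_{PW(\sigma)}^{PW(\sigma')}\phi(w)\,dw+O_*(n^{-1.7}).
\]
On the interval of integration, $w=w_0+O(|w_0|^3+n^{-0.9})$ by \eqref{eq:cubic}. The bound on $\psi''$ then gives $\phi(w)\le\psi'(w_0)+o(1)w_0^2-\kappa/2$. By \eqref{eq:PW} and Lemma~\ref{lem:drift}(b), the length of the interval is at most
\[
(1-cw_0^2)\Delta+2\|\nabla_y(\cE_T\circ v)\|_\infty+O_*(n^{-2}).
\]
The factor $1-cw_0^2$ absorbs the term $o(1)w_0^2$. Since $\Psi(\sigma')-\Psi(\sigma)=(\psi'(w_0)+O(n^{-0.7}))\Delta$ and this is at most $2\Delta$, we conclude that
\[
P\Psi(\sigma')-P\Psi(\sigma)\le(1-\kappa/5)\big(\Psi(\sigma')-\Psi(\sigma)\big)+e_y,
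\]
where the numbers $e_y\geq0$ do not depend on $\sigma$ and $\sum_ye_y\le n^{-0.69}$.

Sum this along a monotone path from $\sigma^-(t)$ to $\sigma^+(t)$. Using also $\langle W\rangle_t\le\langle\Psi\rangle_t$, \eqref{eq:pbar} and \eqref{eq:pstar}, we get
\[
\langle\Psi\rangle_{t+1}\le(1-\kappa/5)\langle\Psi\rangle_t+n^{-0.69}p_t^*,\qquad
p^*_{t+2T+1}\le n^{0.02}\langle\Psi\rangle_t+n^{-0.8}p_t^* .
\]
Since $\kappa\ge n^{-0.53}$ and $\kappa T\to0$, induction gives $\langle\Psi\rangle_t\le(1-\kappa/10)^t$ and $p_t^*\le2n^{0.02}(1-\kappa/10)^t$. Hence $\tmix\le Cn^{1/2+3\zeta}\log n$. As $\zeta$ is arbitrary, Theorem~\ref{thm:mixing} follows.
\end{proof}

\section{Proof of Proposition \ref{prop:closed}}\label{sec:prop}

\subsection{The cavity recursion}\label{sec:cavity}
Fix $a$ and a directed edge $e=(x,p)$ of $\T_d$, with children $e_1,\dots,e_D$. Given a sequence of signs $Y=(Y_s)_{s\ge0}$, run the process from $\pi_a$ on the side of $e$ that contains $x$, with the spin at $p$ forced to follow $Y$. For $t\ge1$, let $b_{e,t}(X,Y)$ be the conditional expectation of $v_x(\sigma(t-1))$ given that $\sigma_x(s)=X_s$ for all $s<t$. Put $b_{e,0}=a_x$. Then $b_{e,t}$ depends only on $X_s,Y_s$ with $s<t$, and the spin at $x$ follows $X$ up to time $t$ with probability
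\[
\prod_{s\le t}\frac{1+\theta X_sb_{e,s}(X,Y)}2 .
\]
We define $u_e(t)\in[-1,1]$ as the average of $b_{e,t}$ over uniformly distributed $X$ and $Y$.

Consider the event that $x$ follows $X$ and its $D$ children follow $\xi^1,\dots,\xi^D$. It says that each subtree, driven by $X$, produces $\xi^i$, and that $x$, driven by $\xi$ and $Y$, produces $X$. These $D+1$ events are independent. Therefore
\begin{equation}\label{eq:cavity}
b_{e,t+1}(X,Y)=\frac{\sE[V_t\,\Omega]}{\sE[\Omega]},\qquad
\Omega=\prod_{s<t}(1+\theta X_{s+1}V_s)\prod_{s\le t}\prod_{i=1}^D\big(1+\theta\xi_s^ib_{e_i,s}(\xi^i,X)\big),
\end{equation}
where $V_s=\sgn(\sum_i\xi_s^i+Y_s+X_s/2)$ and $\sE$ averages over independent uniform signs $\xi_s^i$. For the same reason, in the process on the whole tree,
\begin{equation}\label{eq:twosided}
\mu_x(t)=\sE_{X,Y}\Big[b_{e,t}(X,Y)\prod_{s<t}\big(1+\theta X_sb_{e,s}(X,Y)\big)\big(1+\theta Y_sb_{\bar e,s}(Y,X)\big)\Big],
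\end{equation}
where $\sE_{X,Y}$ averages over uniform $X$ and $Y$.

\subsection{The expansion}
We now repeat \eqref{eq:cavity} with the numbers $u_f(s)$ replaced by free variables. Let $\theta$ be complex with $|\theta|\sqrt d<2$; this covers $|\lambda|<3/2$. Put $K=d^{1/16}$. Take commuting variables with the following weights:
\[
u_f(s):\ 2,\qquad\tau_s:\ 16,\qquad X_s:\ K,\qquad Y_s:\ K^2,\qquad\xi^i_s:\ 1 .
\]
The last three kinds square to $1$. The weight of a reduced monomial is the product of the weights of its factors, and the norm of a series is the weighted $\ell^1$ norm of its coefficients. The series of finite norm form a Banach algebra. The $\tau_s$ are the switches mentioned in the introduction.

We define series $B_{e,t}=F_{e,t}+\beta_{e,t}$ for $t\geq1$, where $F_{e,t}$ consists of the monomials that contain no $X$ or $Y$. Put $\beta_{e,0}=0$ and, recursively,
\begin{gather*}
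L_s=\prod_{i=1}^D\Big(1+\theta\xi^i_s\big(u_{e_i}(s)+\tau_s\beta_{e_i,s}(\xi^i,X)\big)\Big),\qquad Q_s=1+\theta\tau_{s+1}X_{s+1}V_s,\\
Z_t=\sE\Big[L_t\prod_{s<t}Q_sL_s\Big],\qquad B_{e,t+1}=Z_t^{-1}\,\sE\Big[V_tL_t\prod_{s<t}Q_sL_s\Big].
\end{gather*}
The leading terms will be
\[
L_s^0=\prod_{i=1}^D\big(1+\theta\xi_s^iu_{e_i}(s)\big),\qquad V_s^0=\sgn\Big(\sum_i\xi_s^i\Big),\qquad\cG_{e,t}=\sE[V_t^0L_t^0],
\]
with $\sgn(0)=0$.

\begin{lem}\label{lem:expansion}
For every $t\ge0$, the series $Z_t$ is invertible and $\|B_{e,t+1}-\cG_{e,t}\|\le C/K$. For $1\le r\le t$, setting $\tau_r=0$ in $B_{e,t+1}$ gives $B_{e,t+1-r}$ with all times increased by $r$.
\end{lem}

\begin{proof}
We use induction on $t$. From the earlier bounds we only use $\|\beta_{f,s}\|\le1$ for $s\le t$, so the constant $C$ does not grow with $t$.

\emph{Step 1: a single time.} For $S\subset\{0,\dots,s-1\}$, let $\rho_{s,S}$ be the norm of the part of $\tau_s\beta_{e_i,s}(\xi^i,X)$ whose monomials contain $\xi^i_r$ exactly for $r\in S$. It does not depend on $i$. A monomial of $\beta_{e_i,s}(X,Y)$ with $j$ factors $X$ and $l$ factors $Y$ has $j+l\ge1$, and the substitution $(X,Y)\to(\xi^i,X)$ divides its weight by $K^{j+l}$. Hence
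\begin{equation}\label{eq:rho}
\sum_SA^{|S|}\rho_{s,S}\le16A/K\qquad\text{for }1\le A\le K .
\end{equation}

Let $\sE_s$ average over $\xi_s=(\xi_s^i)_i$, and write $\xi_s^J=\prod_{i\in J}\xi_s^i$. For a series $W$, put $|W|_s=\max_J\|\sE_s[\xi_s^JW]\|$. Expanding $W'$ in the $\xi_s^J$ shows that
\begin{equation}\label{eq:integrate}
\|\sE_s[WW']\|\le|W|_s\,\|W'\| .
\end{equation}
For a polynomial $f$, let $\|f\|_2$ be the weighted sum, over monomials in the variables other than $\xi_s$, of the $L^2(\xi_s)$ norms of their coefficients. Parseval's identity and Cauchy--Schwarz give
\begin{equation}\label{eq:parseval}
\sum_{|J|=j}|\theta|^j\,\|\sE_s[f\xi_s^J]\|\le|\theta|^j\binom Dj^{1/2}\|f\|_2\le\frac{2^j}{\sqrt{j!}}\,\|f\|_2 .
\end{equation}
Let $\Xi(z)=\sum_j(2z)^j/\sqrt{j!}$, an entire function. Multiplication by $\xi_s^J$ preserves $\|f\|_2$, so \eqref{eq:parseval} gives $|fL_s^0|_s\le\Xi(2)\|f\|_2$.

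Expand the product $L_s$ as $L_s^0+\sum_SL_{s,S}$. Here $L_{s,S}$ collects the terms with at least one factor $\beta$ for which the union of the corresponding sets is $S$. By \eqref{eq:parseval}, $|fL_{s,S}|_s\le\ell_{s,S}\|f\|_2$, where
\[
\ell_{s,S}=\sum_{j\ge1}\frac{2^j}{\sqrt{j!}}\sum_{k=1}^j\binom jk2^{j-k}\sum_{S_1\cup\dots\cup S_k=S}\rho_{s,S_1}\cdots\rho_{s,S_k}.
\]
Put $A_0=2e\,\Xi(2)$. By \eqref{eq:rho},
\[
\sum_S(2A_0)^{|S|}\ell_{s,S}\le\Xi(2+32A_0/K)-\Xi(2)\le C/K .
\]

The difference $V_s-V_s^0$ vanishes unless $|\sum_i\xi_s^i|\le1$. So $\|V_s-V_s^0\|_2\le CK^3d^{-1/4}=C/K$, and then $\|Q_s-1\|_2\le CK|\theta|\le C/K$. Consequently each of
\[
Q_sL_s-L_s^0,\qquad L_s-L_s^0,\qquad V_sL_s-V_s^0L_s^0
\]
can be written as $\sum_S\omega_{s,S}$, where $\omega_{s,S}$ involves $\xi_r$ only for $r\in S\cup\{s\}$, and
\[
|\omega_{s,S}|_s\le\eta_{s,S}:=2\ell_{s,S}+\mathbf 1_{\{S=\emptyset\}}C/K .
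\]
We call $(s,S)$ a \emph{link} with support $S\cup\{s\}$. By the induction hypothesis on the switches, $\rho_{s,S}\le\rho_{t,S+t-s}$, and so $\eta_{s,S}\le\eta_{t,S+t-s}$. At most $|S|+1$ translates of $S\cup\{t\}$ contain a given time $r$. Therefore
\begin{equation}\label{eq:links}
\sum_{s\le t}\ \sum_{S:\ r\in S\cup\{s\}}A_0^{|S|+1}\eta_{s,S}\le A_0\sum_S(2A_0)^{|S|}\eta_{t,S}\le\alpha:=C/K .
\end{equation}

\emph{Step 2: grouping the links.} In $Z_t$, choose at each time $s$ either $L_s^0$ or one term $\omega_{s,S}$. Group the chosen links into connected families, two links being adjacent when their supports meet. The average $\sE$ factorizes over the families and the uncovered times, and each uncovered time contributes $\sE_sL_s^0=1$. Hence $Z_t=Z(\{0,\dots,t\})$, where
\[
Z(I)=\sum_{\{\Gamma_1,\dots,\Gamma_k\}\text{ disjoint subsets of }I}z(\Gamma_1)\cdots z(\Gamma_k)
\]
and $z(\Gamma)$ is the total contribution of the connected families whose supports have union $\Gamma$. Apply \eqref{eq:integrate} from the latest time of $\Gamma$ to the earliest. This shows that one family contributes at most $\Xi(2)^{|\Gamma|}\prod\eta_{s,S}$ in norm.

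Give each link the mass $(2\Xi(2))^{|S|+1}\eta_{s,S}$, and each family the product of the masses of its links. Let $M_k$ be $1$ plus the maximum over $r$ of the total mass of connected families of at most $k$ links that cover $r$. Such a family consists of its links through $r$, together with at most one smaller connected family attached at each point of their supports. If $M_k\le e$, then \eqref{eq:links} gives $M_{k+1}\le e^\alpha\le e$. Since $M_0=1$, we conclude that
\begin{equation}\label{eq:polymer}
\sum_{\Gamma\ni r}2^{|\Gamma|}\|z(\Gamma)\|\le e^\alpha-1\le2\alpha .
\end{equation}

\emph{Step 3: the ratio.} We show by induction on $|I|$ that $Z(I)$ is invertible and that $\|Z(I\setminus\{r\})/Z(I)-1\|\le4\alpha\le1$ for $r\in I$. We have
\[
\frac{Z(I)}{Z(I\setminus\{r\})}=1+\sum_{\Gamma:\ r\in\Gamma\subset I}z(\Gamma)\frac{Z(I\setminus\Gamma)}{Z(I\setminus\{r\})}.
\]
By induction the last fraction has norm at most $2^{|\Gamma|-1}$. So the sum has norm at most $\alpha$ by \eqref{eq:polymer}, and the assertion follows.

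Expand the numerator of $B_{e,t+1}$ in the same way. If $V_t^0L_t^0$ is chosen at time $t$, then no other factor involves $\xi_t$, and $\cG_{e,t}$ factors out. Otherwise $t$ is covered by a family. Thus, with $I=\{0,\dots,t\}$,
\[
B_{e,t+1}=\cG_{e,t}\frac{Z(I\setminus\{t\})}{Z(I)}+\sum_{\Gamma\ni t}z'(\Gamma)\frac{Z(I\setminus\Gamma)}{Z(I)},
\]
where $z'$ also satisfies \eqref{eq:polymer} with $r=t$. Since $\|\cG_{e,t}\|\le\Xi(2)$, we get $\|B_{e,t+1}-\cG_{e,t}\|\le C/K$.

\emph{Step 4: the switches.} Set $\tau_r=0$. Then $Q_{r-1}=1$ and $L_r=L_r^0$. For $r<s\le t$, by induction, $\beta_{e_i,s}$ becomes the shift of $\beta_{e_i,s-r}$. So the times before $r$ contribute the same factor $Z_{r-1}$ to the numerator and the denominator, and what remains is the shift of $B_{e,t+1-r}$.
\end{proof}

\subsection{Identification of the remainders}
\begin{proof}[Proof of Proposition~\ref{prop:closed}]
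By induction, $B_{e,t}$ is holomorphic in $\theta$, real for real $\theta$, equivariant under automorphisms of the tree, and odd under a simultaneous sign change of $u,X,Y$. It involves $u_f(s)$ only for $s<t$ and descendants $f$ of $e$ of generation at most $t-s$, and it involves $\tau_s$ only for $1\le s<t$.

For real $\theta$, substitute $\tau\equiv1$ and the array $u$ of Section~\ref{sec:cavity}. Comparing with \eqref{eq:cavity}, induction on $t$ shows that $B_{e,t}$ becomes $b_{e,t}$. Hence $F_{e,t}$ becomes $u_e(t)$, and $\beta_{e,t}$ becomes $b_{e,t}-u_e(t)$.

Let $F^{(k)}$ be the part of $F_{e,k}-\cG_{e,k-1}$ whose monomials contain all of $\tau_1,\dots,\tau_{k-1}$. Sort the monomials of $F_{e,t}-\cG_{e,t-1}$ by the largest $r\in\{0,\dots,t-1\}$ for which $\tau_r$ is absent. By Lemma~\ref{lem:expansion}, those with a given $r$ form the shift of $F^{(t-r)}$. Setting $\tau\equiv1$ divides their weight by at least $16^{t-r-1}$. As $t$ is arbitrary,
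\[
\sum_{k\ge1}16^{k-1}\big\|F^{(k)}|_{\tau\equiv1}\big\|\le C/K .
\]
We take $R_k=F^{(k)}|_{\tau\equiv1}$, and add $\cG_{e,0}-g((\sB u(0))_e)$ to $R_1$. This gives \eqref{eq:closed}.

The added term has norm $o(1)$ as $d\to\infty$, uniformly in $\theta$. To see this, note that the part of $\cG_{e,0}$ of degree $j$ is $g_{j,D}(\theta\sqrt D)^j$ times the average of the square-free monomials of degree $j$ in the $u_{e_i}(0)$. Here $g_{j,D}$ does not depend on $\theta$, and $|g_{j,D}|\le1/\sqrt{j!}$ by Parseval's identity. For real $z$, the central limit theorem gives $\sum_jg_{j,D}z^j\to\operatorname{erf}(z/\sqrt2)$, so each coefficient converges. The average of the square-free monomials differs from $(\sB u(0))_e^j$ by $o(1)$ in norm. Dominated convergence, with the bound $4^j/\sqrt{j!}$, proves the assertion.

Finally, put $\tilde b_s=u_e(s)+\tau_s\beta_{e,s}(X,Y)$ and $\tilde b'_s=u_{\bar e}(s)+\tau_s\beta_{\bar e,s}(Y,X)$, and define
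\[
F'_{e,t}=\sE_{X,Y}\Big[\beta_{e,t}\prod_{s<t}(1+\theta X_s\tilde b_s)(1+\theta Y_s\tilde b_s')\Big].
\]
By \eqref{eq:twosided}, this series evaluates to $\mu_x(t)-u_e(t)$. Lower the weights of $X$ and $Y$ to $1$, so that $\theta\tilde b_s$ and $\theta\tilde b'_s$ have norm at most $18|\theta|\le1$. Averaging from the latest time to the earliest replaces $X_s$ by $\theta\tilde b_s$ and $Y_s$ by $\theta\tilde b_s'$, and this does not increase the norm. So $\|F'_{e,t}\|\le\|\beta_{e,t}\|\le C/K$. Setting $\tau_r=0$ turns $F'_{e,t}$ into the shift of $F'_{e,t-r}$. Sorting its monomials as before gives the remainders $R_k'$, together with \eqref{eq:observable} and \eqref{eq:norm}.
\end{proof}

\section{Proof ingredients of Theorems \ref{thm:main} and \ref{thm:mixing}}\label{sec:ingredients}
It remains to prove Lemmas \ref{lem:onestep}, \ref{lem:lift}, \ref{lem:response} and \ref{lem:drift}.

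\begin{proof}[Proof of Lemma~\ref{lem:onestep}]
(a) Let $a\le a'$ be the votes in the two configurations at time $t-1$. Then $p_t(z)=\frac\theta2\E[a'_z-a_z]$ and $p_{t+1}(x)=\frac\theta2\E[\pi_{a'}(v_x)-\pi_a(v_x)]$. The derivative of $\pi_a(v_x)$ in $a_z$ is $\theta$ times the probability that $z$ is pivotal for $v_x$. Given $\sigma_x$, this requires a sum of $D$ or $d$ independent signs, with means in $[-\theta,\theta]$, to take one specified value. By Fourier inversion the probability is at most
\[
\frac1\pi\int_{-\pi/2}^{\pi/2}\big(1-(1-\theta^2)\sin^2k\big)^{D/2}dk=(1+o(1))\sqrt{\frac2{\pi d}} .
\]
Integrating from $a$ to $a'$ proves (a).

(b) Choose $\alpha_1$ small and then $\alpha_2$ with $\alpha_1<\alpha_2<\operatorname{erf}(\frac{\sqrt\pi}2\cdot1.1\,\alpha_1)$. The sum has mean at least $\theta\alpha_1D$ and variance in $[(1-\theta^2)D,D]$. Apply the Berry--Esseen theorem if $\theta\le1/2$, and Chebyshev's inequality otherwise.
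\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
We first bound derivatives on the tree. For a smooth function $f$ on a cube, put
\[
\|f\|_{(k)}=\sum_{z_1,\dots,z_k}\sup|\partial_{z_1}\cdots\partial_{z_k}f| .
\]
A remainder satisfies $\|R\|_{(1)}\le\|R\|$ and $\|R\|_{(k)}\le C\|R\|$ for $k\le3$. Regard $u_e(s)$ as a function of $a$, and let $N_k(t)=\max_{s\le t}\|u_e(s)\|_{(k)}$. By \eqref{eq:closed} and the chain rule,
\begin{gather*}
N_1(t+1)\le\lambda_*N_1(t),\qquad N_2(t+1)\le\lambda_*N_2(t)+CN_1(t)^2,\\
N_3(t+1)\le\lambda_*N_3(t)+CN_1(t)N_2(t)+CN_1(t)^3 .
\end{gather*}
So $N_k(t)\le C(1+t)^{k-1}\lambda_*^{kt}$ for $k\le3$. By \eqref{eq:observable} the same bound holds for $\|\mu_x(t)\|_{(k)}$.

Let $\Phi_x$ be the multi-affine extension of $\sigma\mapsto\mu_x^{v(\sigma)}(t)$ on the tree. Its mixed derivatives are averages of discrete differences, and these are averages of mixed derivatives of any other smooth extension. Extending each $v_z$ multi-affinely and using the chain rule, we get
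\[
\|\Phi_x\|_{(k)}\le\chi:=C_*(1+t)^2\lambda_*^{3t}\qquad\text{for }k\le3.
\]

Now pass to $G$. For $m\in[-1,1]^V$ with lift $\tilde m$, put $\hat W(m)=\frac1n\sum_{x\in V}\Phi_{\tilde x}(\tilde m)$, where $\tilde x$ is any lift of $x$. This polynomial agrees with $W_t$ on $\{-1,1\}^V$, and $\hat W(\theta a)=\bar\mu^a_{t+1}$ by the Markov property on the tree. Hence $\cE_t(a)=\E\hat W(\sigma)-\hat W(m)$, where $\sigma$ has law $\pi_a$ and $m=\theta a$. The derivative of $\E\hat W(\sigma)$ in $m_y$ is the average of $\partial_y\hat W$, with the $y$-th coordinate uniform in $[-1,1]$ and the others given by $\sigma$. As in Lindeberg's method, replace the coordinates by those of $m$ one at a time. Taylor's theorem gives
\begin{equation}\label{eq:lindeberg}
|\partial_y\cE_t|\le2\sup|\partial_y^2\hat W|+\sum_z\sup|\partial_y\partial_z^2\hat W| .
\end{equation}

Since $\Phi_x$ is multi-affine, $\partial_z^2\hat W$ only involves pairs of distinct lifts of $z$. For tree vertices put
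\[
r(x;z,z')=\sup|\partial_z\partial_{z'}\Phi_x|+\sum_y\sup|\partial_y\partial_z\partial_{z'}\Phi_x| .
\]
The sum $r_\ell=\sum_xr(x;z,z')$ depends only on the distance $\ell$ between $z$ and $z'$, and it vanishes unless $1\le\ell\le2t+2$. Also $\sum_{z'}r(x;z,z')$ depends only on the distance between $x$ and $z$, so its sums over $x$ and over $z$ agree. Hence $\sum_\ell dD^{\ell-1}r_\ell\le2\chi$.

Write $z\equiv z'$ for two lifts of the same vertex. The deck group acts freely, so in summing an invariant function we may choose which argument is restricted to a set of representatives. Summing \eqref{eq:lindeberg} over $y$ therefore gives at most
\[
\frac2n\sum_{x\in V}\ \sum_{z\equiv z'}r(\tilde x;z,z')
=\frac2n\sum_{z\in V}\ \sum_{z'\equiv\tilde z}r_{\operatorname{dist}(\tilde z,z')}
\le2n^{-0.99}\sum_\ell dD^{\ell-1}r_\ell\le4\chi\,n^{-0.99},
\]
where we used (G2). The same exchange of summation gives $\sum_z\sup|\partial_y\partial_z\hat W|\le\|\Phi_x\|_{(2)}/n$, which is the second assertion.
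\end{proof}

In the last two proofs, averages and $L^p$ norms refer to the uniform probability measure on the directed edges or on the vertices of $G$. The operators $\sB$ and $\sJ$ preserve averages and do not increase $L^p$ norms. We write $(\sS f)_{(x,p)}=f_x$. If $0.9\le\lambda\le\lambda_c$, then \eqref{eq:observable} and \eqref{eq:lip} give $\|u(t)\|_\infty\le m_{t+1}/\theta+\delta\sum_{j\ge1}16^{-j}\|u(t-j)\|_\infty$, and so
\begin{equation}\label{eq:small}
\sup_a\|u(t)\|_\infty\to0\qquad\text{as }t\to\infty ,
\end{equation}
uniformly in $G$.

\begin{proof}[Proof of Lemma~\ref{lem:response}]
A dot denotes the derivative in $a_z$. Let $y_t$ be the average of $\dot u(t)$, so that $y_0=1/n$, and put $M_t=\sum_{j=0}^t8^{-j}\|\dot u(t-j)\|_1$. By \eqref{eq:closed}--\eqref{eq:lip},
\[
\|\dot u(t+1)-\sS\dot\mu(t+1)\|_1\le\delta M_t,\qquad\|\dot u(t+1)-g'(\sB u(t))\,\sB\dot u(t)\|_1\le\delta M_t .
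\]
By monotonicity $\dot\mu\ge0$, so the negative part of $\dot u(t+1)$ has $L^1$ norm at most $\delta M_t$. With \eqref{eq:g}, it follows that
\[
y_{t+1}\ge0.4\,y_t-C\delta M_t,\qquad M_{t+1}\le y_{t+1}+(\tfrac18+2\delta)M_t .
\]
By induction, $M_t\le4y_t$ and $y_{t+1}\ge y_t/3$ for all $t$. Hence both $\partial\bar\mu_t^a/\partial a_z$ and $\hat y_t=\sum_j\gamma_jy_{t-j}$ equal $(1+O(\delta))y_t$.

Differentiate \eqref{eq:closed} and average over the edges. The linear terms give $\sum_jc_jy_{t+1-j}+O(2^{-t}M_t)$. The nonlinear part of $g$ contributes $O(\|u(t)\|_\infty^2M_t)$. As in \eqref{eq:lip}, the nonlinear part of $R_k$ contributes at most
\[
\|R_k\|\,8^kM_t\max_{0\le j<k}\|u(t-j)\|_\infty^2 .
\]
By \eqref{eq:norm} and \eqref{eq:small}, these errors add up to $o(1)M_t$ as $t\to\infty$. So $\hat y_{t+1}=(\Lambda+o(1))\hat y_t$ by \eqref{eq:w}, uniformly in $G$, $a$ and $z$. The ratios $\hat y_{t+1}/\hat y_t$ are also bounded above and below by positive constants, and the lemma follows.
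\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drift}]
\emph{Step 1: the array becomes constant.} Let $[f]$ denote the standard deviation of $f$, and let $(\sI u)_x$ be the average of $u$ over the $d$ edges directed into $x$. Then $\sI\sS$ is the random walk operator of $G$, and $\sB=\sS\sI+(\sS\sI-\sJ)/D$. Write
\[
u(t+1)=\sS\,g(\sI u(t))+E(t+1).
\]
Comparing with the array in which each $u(s)$ is replaced by its average, \eqref{eq:lip} gives $[E(t+1)]\le C\delta\sum_{j\ge0}16^{-j}[u(t-j)]$. By (G1),
\[
[\sI u(t+1)]\le Cd^{-1/2}[u(t)]+[E(t+1)],\qquad[u(t+2)]\le1.1\,[\sI u(t+1)]+[E(t+2)] .
\]
Hence $[u(t+2)]\le C\delta\sum_{j\ge0}16^{-j}[u(t+1-j)]$, and by induction $[u(t)]\le2^{1-t}$. So the averages $u_t$ of $u(t)$, together with $\bar\mu_t$, satisfy \eqref{eq:closed} and \eqref{eq:observable} for constant arrays, up to errors $O(2^{-t})$. We use the notation of Section~\ref{sec:scalar} for this sequence, and put $\eta_t=(2/3)^t$.

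\emph{Step 2: the past is controlled by the present.} Let $(z_t)$ be bounded by $2$, and put $Z_t=\max_j(2/3)^j|z_{t-j}|$. Suppose that, for some $t_1=O_*(1)$,
\[
|z_{t+1}|\ge0.74\,|z_t|-O(\delta Z_t+2^{-t})\qquad\text{for }t\ge t_1 .
\]
We claim that $Z_t\le|z_t|+O_*(\eta_t)$. Put $Z'_t=\max\{Z_t,C_*\eta_t\}$, with $C_*$ so large that $Z'_{t_1}=C_*\eta_{t_1}$ and the error above is at most $0.04Z'_t$. We have $Z'_{t+1}=\max\{|z_{t+1}|,\frac23Z'_t\}$. So $Z'_t=C_*\eta_t$ until the first time at which $Z'_t=|z_t|$, and from then on the hypothesis preserves the latter equality. This proves the claim.

By \eqref{eq:rough} the claim applies to $z_t=u_t$. Therefore both $w_t$ and $\bar\mu_t$ equal $(1+O(\delta))u_t+O_*(\eta_t)$, and \eqref{eq:fine} gives
\[
w_{t+1}=\Lambda w_t+O(|w_t|^3)+O_*(\eta_t).
\]
If $\Lambda>1$, choose $L$ with $\Lambda^L\ge8$, then $\omega$ small, and then $t_0$ large. If $\bar\mu_{t_0}\in[\omega,2\omega]$, then $w_{t_0}\in[\omega/2,3\omega]$, so $w_{t_0+L}\ge3\omega$ and $\bar\mu_{t_0+L}\ge2\omega$. This proves (a).

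\emph{Step 3: differences at the critical point.} Let $\Lambda=1$, and let primes refer to $a'$. By \eqref{eq:lip} and \eqref{eq:small}, the claim of Step 2 also applies to $z_t=u'_t-u_t$. Put
\[
s_t=(u_t^2+u_t'^{\,2})z_t,\qquad S_t=(U_t^2+U_t'^{\,2})Z_t .
\]
Then $S_t\le|s_t|+O_*(\eta_t)$ and $S_{t-j}\le4^jS_t$. By \eqref{eq:g}, $q(u_t')-q(u_t)=h_ts_t$ with $h_t\asymp1$. At times $t$ and $t+1$, the nonlinear parts of $\sum_kR_k$ and of $\sum_kR'_k$ differ between the two sequences by $O(\delta S_t)$. So by \eqref{eq:w}, the increments $I_t=z_{t+1}-z_t$ satisfy
\[
\sum_{j\ge0}\gamma_jI_{t-j}=-h_ts_t+O(\delta S_t+2^{-t}).
\]
Since $\gamma_0=1$ and $\gamma_j=O(\delta16^{-j})$ for $j\geq1$, induction gives $|I_t|\le C(S_t+2^{-t})$. Inserting this bound for $j\ge1$, we get $I_t=-h_ts_t+O(\delta S_t+2^{-t})$.

Now take the increment of $\bar\mu_t'-\bar\mu_t$ in \eqref{eq:observable}. The linear part of $\sum_kR_k'$ contributes $O(\delta\sum_{j\ge1}16^{-j}|I_{t-j}|+2^{-t})$, and the nonlinear part contributes $O(\delta S_t)$. Hence
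\[
(\bar\mu'_{t+1}-\bar\mu_{t+1})-(\bar\mu'_t-\bar\mu_t)=-(h_t+O(\delta))s_t+O_*(\eta_t).
\]
Finally, $\bar\mu_t'-\bar\mu_t=(1+O(\delta))z_t+O_*(\eta_t)$ by \eqref{eq:lip}, and so
\[
s_t=(1+O(\delta))(\bar\mu_t^2+\bar\mu_t'^{\,2})(\bar\mu_t'-\bar\mu_t)+O_*(\eta_t).
\]
This proves (b).
\end{proof}

\small
\begin{thebibliography}{99}
\bibitem{BG} M. Bramson and L. Gray. The majority vote process and other consensus processes on trees. \emph{Ann. Appl. Probab.}, 31, 2021.
\bibitem{CSHZH} H. Chen, C. Shen, G. He, H. Zhang and Z. Hou. Critical noise of majority-vote model on complex networks. \emph{Phys. Rev. E}, 91, 2015. arXiv:1609.03248.
\bibitem{CCYZ} X. Chen, Z. Chen, Y. Yin and X. Zhang. Rapid mixing at the uniqueness threshold. arXiv:2411.03413.
\bibitem{DA} G. Del Ferraro and E. Aurell. Dynamic message-passing approach for kinetic spin models with reversible dynamics. arXiv:1409.4684.
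\bibitem{DM} A. Dembo and A. Montanari. Gibbs measures and phase transitions on sparse random graphs. \emph{Braz. J. Probab. Stat.}, 24, 2010.
\bibitem{DH} J. Ding and F. Huang. Non-ergodicity for the noisy majority vote process on trees. arXiv:2501.16202.
\bibitem{Fr} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.}, 195, 2008.
\bibitem{Gl} J. P. Gleeson. Binary-state dynamics on complex networks: pair approximation and beyond. \emph{Phys. Rev. X}, 3, 2013.
\bibitem{GJH} G. Grinstein, C. Jayaprakash and Y. He. Statistical mechanics of probabilistic cellular automata. \emph{Phys. Rev. Lett.}, 55, 1985.
\bibitem{GK} C. Gruber and H. Kunz. General properties of polymer systems. \emph{Comm. Math. Phys.}, 22, 1971.
\bibitem{HS} T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Comm. Math. Phys.}, 128, 1990.
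\bibitem{KM} Y. Kanoria and A. Montanari. Majority dynamics on trees and the dynamic cavity method. \emph{Ann. Appl. Probab.}, 21, 2011.
\bibitem{LRW} D. Lacker, K. Ramanan and R. Wu. Marginal dynamics of probabilistic cellular automata on trees. arXiv:2510.22533.
\bibitem{LLP} D. A. Levin, M. J. Luczak and Y. Peres. Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability. \emph{Probab. Theory Related Fields}, 146, 2010.
\bibitem{MS} E. Mossel and A. Sly. Exact thresholds for Ising--Gibbs samplers on general graphs. \emph{Ann. Probab.}, 41, 2013.
\bibitem{dO} M. J. de Oliveira. Isotropic majority-vote model on a square lattice. \emph{J. Stat. Phys.}, 66, 1992.
\bibitem{PM} L. F. C. Pereira and F. G. B. Moreira. Majority-vote model on random graphs. \emph{Phys. Rev. E}, 71, 2005.
\bibitem{PS} K.-I. Prodromidis and A. Sly. Polynomial mixing of the critical Ising model on sparse Erd\H{o}s--R\'enyi graphs. arXiv:2510.07254.
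\end{thebibliography}
\end{document}
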